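\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Fl}{\mathsf F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Counting Nodal Domains in Random Regular Graphs}
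\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $d\ge3$. We show that, with high probability, each nontrivial eigenvector of a random $d$-regular graph on $n$ vertices has $\cN_d(\lambda)n+O(n^{1-c})$ nodal domains. Here $\lambda$ is the eigenvalue and $\cN_d(\lambda)$ is the density of nodal domains of the Gaussian wave, which is positive exactly when $\lambda<2\sqrt{d-1}$. We also prove that all these eigenvectors converge to the Gaussian wave at a polynomial rate, up to and including the spectral edges, and we find the sizes of their giant nodal domains.
\end{abstract}

\section{Introduction}
By a theorem of Courant, the $k$th Laplace eigenfunction of a bounded domain has at most $k$ regions of constant sign. On a graph, such regions can be defined in two ways, which differ in their treatment of zeros.

\begin{definition}[Nodal domains]
Let $f$ be a real function on the vertices of a graph. A \emph{strong nodal domain} of $f$ is a connected component of $\{f>0\}$ or of $\{f<0\}$. A \emph{weak nodal domain} is a connected vertex set on which $f$ does not take both signs, and which is maximal with this property.
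\end{definition}

Courant's upper bound carries over to graphs \cite{DGLS}, but lower bounds are scarce. Ganguly, McKenzie, Mohanty and Srivastava \cite{GMMS} proved one for random $d$-regular graphs: with high probability, all adjacency eigenvectors with $\lambda\le-2\sqrt{d-2}-\alpha$ have $\Omega(n/\log^{301}n)$ nodal domains. We determine the number of domains throughout the spectrum, with a power-saving error.

The answer involves the \emph{Gaussian wave} $\Psi$ with eigenvalue $\lambda$. This is the unique centered, automorphism-invariant Gaussian process of variance one on the $d$-regular tree $\T$ that satisfies $A_\T\Psi=\lambda\Psi$ \cite{Elo09}. Let $\cC$ be its nodal domain containing the root $o$, and put
\[
\cN_d(\lambda):=\E\big[1/|\cC|\big],\qquad \theta_d(\lambda):=\Pr\big[\Psi_o>0,\ |\cC|=\infty\big].
\]
An eigenvector is \emph{nontrivial} if it is orthogonal to the constants. Our results hold for both weak and strong domains.

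\begin{theorem}\label{thm:main}
For each $d\ge3$ there is $c>0$ such that a uniformly random $d$-regular graph $G$ on $n$ vertices has the following property with probability $1-O(n^{-1/2})$. Every nontrivial eigenvector of $A_G$, with eigenvalue $\lambda$, has
\[
\cN_d(\lambda)\,n+O(n^{1-c})
\]
nodal domains. In particular, for fixed $\alpha>0$, every eigenvector with $\lambda\le 2\sqrt{d-1}-\alpha$ has $\Theta(n)$ nodal domains.
\end{theorem}

The threshold $2\sqrt{d-1}$ is optimal, since $\cN_d$ vanishes there. By Proposition~\ref{prop:density}, the main term dominates even when $\alpha=C(\log\log n)^{-2}$. We do not determine the order of the count closer to the top edge, and our exponent $c$ is small and presumably not optimal.

The same proof gives a quantitative form of Berry's random wave conjecture for these graphs. Let $\pi:\T\to G$ be a random covering map: $\pi(o)$ is uniform, and the neighbors are assigned outwards in uniformly random order.

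\begin{theorem}\label{thm:wave}
For each $d\ge3$ there is $c>0$ such that the following holds for every fixed ball $B\subset\T$ with probability $1-O(n^{-1/2})$. For every nontrivial eigenvector $f$ with $\|f\|_2^2=n$, and the wave $\Psi$ with the same eigenvalue,
\[
\sup_{x\in\R^B}\Big|\Pr_\pi\big[f(\pi(v))\le x_v\ \forall v\in B\big]-\Pr\big[\Psi_v\le x_v\ \forall v\in B\big]\Big|=O_B(n^{-c}).
\]
\end{theorem}

Thus the singleton domains, which are the ones found in \cite{GMMS}, number $\Pr[|\cC|=1]\,n+O(n^{1-c})$. This is linear in $n$ for all $\lambda\le-\alpha$. Another consequence is no-gaps delocalization: for $t\ge n^{-c/2}$, any $tn$ vertices carry an $\Omega(t^3)$ fraction of $\|f\|_2^2$.

Our last result is global, and does not follow from local convergence alone. In it, an eigenvalue outside $[-2\sqrt{d-1},2\sqrt{d-1}]$ is replaced by the nearest endpoint.

\begin{theorem}\label{thm:giant}
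Fix $d\ge3$ and $\gamma>0$. With probability $1-O(n^{-1/2})$, for every nontrivial eigenvector and each sign, the largest nodal domain of that sign has size within $\gamma n$ of $\theta_d(\lambda)n$, and all other domains of that sign have size at most $\gamma n$.
\end{theorem}

\subsection{History and Related Work}
\noindent{\em Random Graphs.}
Dekel, Lee and Linial \cite{DLL} proved that eigenvectors of dense Erd\H{o}s--R\'enyi graphs have boundedly many nodal domains. Their simulations suggested that sparse regular graphs have many. The theorem of \cite{GMMS} confirmed this near the bottom of the spectrum. That paper also shows that two domains cover a constant fraction of the vertices when $d$ is large. For random graphs, Theorem~\ref{thm:giant} identifies this fraction for every $d$.

\medskip\noindent{\em Random Matrix Theory and Graph Limits.}
Backhausz and Szegedy \cite{BS19} used an entropy inequality and the heat flow to show that every nontrivial eigenvector is locally close to a multiple of $\Psi$; see \cite{DM} for other models. Their theorem allows the multiple to be zero, in which case it says nothing about signs. He, Huang and Yau \cite{HHY} proved that the multiple is one for any fixed number of extreme eigenvectors.

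The closest work to ours is that of He, Huang and Wang \cite{HHW}. They proved that the multiple is one for all eigenvectors in a fixed compact subinterval of the open bulk. They obtain a polynomial error for fourth moments, and convergence of the law without a rate. Combined with \cite{BS19}, these two papers yield the count in Theorem~\ref{thm:main} with error $o(n)$ for the eigenvectors they cover, and we regard that case as known. They do not cover the transition between bulk and edge, which meets the range treated in \cite{GMMS}.

What is new here is the uniformity over the whole spectrum, the polynomial rates for the law and for the nodal count, and Theorem~\ref{thm:giant}. We borrow two main ideas. The Gaussian perturbation in Section~\ref{sec:noise} is the one used in \cite{HHW}, which we carry to the edges. The monotonicity behind Lemma~\ref{lem:fisher} is from \cite{BS19}. The main new ingredient is the stability argument in the rest of Section~\ref{sec:stable}.

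\medskip\noindent{\em Mathematical Physics.}
Berry \cite{Berry} proposed Gaussian waves as a model for chaotic eigenfunctions. Elon \cite{Elo08} formulated the analogous conjecture for regular graphs and used it to predict nodal counts. Elon and Smilansky \cite{ES} used it to predict percolation of level sets. Theorems~\ref{thm:main} and~\ref{thm:giant} show that the Gaussian model gives the right nodal count and the right giant domains.

\subsection{The limiting density}
We first locate the range where the main term is positive. Write $q=d-1$ and $\lambda_*=2\sqrt q$. The covariance of $\Psi$ at distance $r$ is the polynomial $\phi_\lambda(r)$ in $\lambda$ given by
\begin{equation}\label{eq:rec}
\phi_\lambda(0)=1,\qquad \phi_\lambda(1)=\lambda/d,\qquad q\phi_\lambda(r+1)=\lambda\phi_\lambda(r)-\phi_\lambda(r-1).
\end{equation}

\begin{prop}\label{prop:density}
Let $|\lambda|<d$. If $\lambda\ge\lambda_*$, then $\cN_d(\lambda)=0$. If $\lambda\le\lambda_*-\alpha$ with $0<\alpha\le1$, then $\cN_d(\lambda)\ge\exp(-e^{C/\sqrt\alpha})$, where $C=C(d)$. Also, $\Pr[|\cC|=1]>0$ if and only if $\lambda<0$.
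\end{prop}
\begin{proof}
On a finite positive domain $D$ we have $A_D\Psi\ge\lambda\Psi$, so $\|A_D\|\ge\lambda$. Finite subtrees of $\T$ have norm less than $\lambda_*$, which proves the first claim.

Suppose $\phi_\lambda(r)<0$. For $v$ at distance $r$ from $o$, the variables $\Psi_v-\phi_\lambda(r)\Psi_o$ are independent of $\Psi_o$. By Chebyshev's inequality they are all below $2d^{r/2}$ with probability at least $3/4$. Hence
\begin{equation}\label{eq:finite}
\Pr[\cC\subseteq B(o,r-1)]\ge\tfrac34\Pr\big[\Psi_o\ge 2d^{r/2}/|\phi_\lambda(r)|\big].
\end{equation}
Taking $r=1$ produces singletons for $\lambda<0$. The eigenvalue equation forbids them for $\lambda\ge0$.

The second claim follows from \eqref{eq:finite} once we find $r\le C/\sqrt\alpha$ with $q^{r/2}\phi_\lambda(r)\le-1/2$. If $\lambda\le-\sqrt q$, take $r=1$. Otherwise $\lambda=\lambda_*\cos\vartheta$ with $c\sqrt\alpha\le\vartheta\le2\pi/3$, and
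\[
q^{r/2}\phi_\lambda(r)=\cos r\vartheta+\tfrac{d-2}{d}\cot\vartheta\,\sin r\vartheta.
\]
This sinusoid has amplitude at least one, so it is at most $-1/2$ for some $r\le2\pi/\vartheta+1$.
\end{proof}

\subsection{Proof outline and organization}
Section~\ref{sec:prelim} collects background. In Section~\ref{sec:noise} we add noise to an eigenvector and round the result, which produces many colorings of $G$. A first moment bound on the number of colorings then forces a certain entropy deficit to be polynomially small.

Section~\ref{sec:stable} studies the smoothed law of the eigenvector on a star, that is, a vertex and its neighbors. A small deficit ties together the Hessians of its log-density at adjacent vertices. Expansion makes this Hessian almost constant, and so the law is almost Gaussian.

In Section~\ref{sec:count} we use the first moment bound again, to show that $G$ and a rounded eigenvector avoid any prescribed very rare event of a colored configuration model. This gives Theorems~\ref{thm:main} and~\ref{thm:wave}. A sprinkling argument in that model gives Theorem~\ref{thm:giant} in Section~\ref{sec:giant}.

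\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Unless stated otherwise, constants $c,C>0$ depend only on $d$ and may change from line to line, and $n$ is large. We write $V$ for the vertex set and $A=A_G$, and we normalize eigenvectors by $\|f\|_2^2=n$. Shannon entropy, differential entropy and total variation distance are denoted by $\Ent$, $h$ and $\TV$. The neighbors of $o$ in $\T$ are $1,\dots,d$, and $S=(o,1,\dots,d)$ is the star at $o$.

\subsection{The colored configuration model}
We generate $G$ from a uniform perfect matching of the half-edges $V\times[d]$, conditioned on being simple. The conditioning event has probability at least $c$ \cite{Wor}.

Let $\cA$ be a finite set of colors. A \emph{template} $\tau$ assigns to each $v\in V$ a tuple $\tau_v=(a_0,\dots,a_d)\in\cA^{d+1}$. We call $a_0$ the color of $v$ and $(a_0,a_i)$ the \emph{type} of the half-edge $(v,i)$. Let $N_{ab}$ be the number of half-edges of type $(a,b)$. A matching is \emph{compatible} with $\tau$ if it always pairs type $(a,b)$ with type $(b,a)$. We only consider templates that have a compatible matching, and we write $\Pr_\tau$ for the uniform law on those matchings.

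A coloring $y\in\cA^V$ of $G$ defines a template $\tau(y)$, which lists the colors of each vertex and its neighbors. In this way, pairs (matching, coloring) correspond bijectively to pairs (template, compatible matching).

Let $\nu_\tau$ be the law of $\tau_v$ for uniform $v$, with the last $d$ entries permuted at random. Its first two entries have law $\nu^e_\tau(a,b)=N_{ab}/(dn)$. Put
\[
\Sigma(\tau):=\Ent(\nu_\tau)-\tfrac d2\Ent(\nu^e_\tau).
\]
The next lemma is a finite form of the star--edge entropy inequality \cite{BC,BS18}.

\begin{lemma}\label{lem:first}
Suppose $|\cA|^{d+1}\le n^{1/10}$. For each $\tau$ let $\cB_\tau$ be an event with $\Pr_\tau[\cB_\tau]\le p$. With probability at least $1-e^{-n^{1/3}}$,
\[
\sum_{y:\ G\in\cB_{\tau(y)}}e^{-n\Sigma(\tau(y))}\le p\,e^{\sqrt n}.
\]
\end{lemma}
\begin{proof}
By Stirling's formula, a uniform matching is compatible with $\tau$ with probability
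\[
\frac{\prod_{a<b}N_{ab}!\,\prod_a(N_{aa}-1)!!}{(dn-1)!!}=\exp\Big(-\frac{dn}2\Ent(\nu^e_\tau)+O(|\cA|^2\log n)\Big).
\]
Each template with $\nu_\tau=\nu$ has mass $e^{-n\Ent(\nu)}$ under $\nu^{\otimes n}$, so there are at most $e^{n\Ent(\nu)}$ of them. There are at most $(n+1)^{|\cA|^{d+1}}$ choices of $\nu$. The sum therefore has expectation at most $p\exp(O(n^{1/10}\log n))$, also after conditioning on simplicity. Apply Markov's inequality.
\end{proof}

We also use the switching form of Azuma's inequality, obtained by exposing the edges one at a time (see \cite{Wor}). If $\Phi$ changes by at most $K$ when two edges are switched compatibly, then
\begin{equation}\label{eq:azuma}
{\Pr}_\tau\big[|\Phi-\E_\tau\Phi|\ge x\big]\le2\exp\big(-cx^2/(K^2n)\big).
\end{equation}
This remains true if the edges carry independent marks, each affecting $\Phi$ by at most $K$.

\subsection{The spectrum of random regular graphs}
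For $\im z>0$ write $z=q\zeta+1/\zeta$ with $|\zeta|<q^{-1/2}$. The resolvent $\cR^\T=(A_\T-z)^{-1}$ has the bounded entries $-\zeta^{1+\mathrm{dist}(x,y)}/(1-\zeta^2)$. Its diagonal entry $m(z)$ is the Stieltjes transform of the Kesten--McKay law $\varrho$. The density of $\varrho$ vanishes like a square root at $\pm\lambda_*$, so for small $\eta$,
\begin{equation}\label{eq:imm}
c\sqrt\eta\le\im m(\lambda+i\eta)\le C\qquad(|\lambda|\le\lambda_*+\eta).
\end{equation}
Integrating $m$ gives $\int\log|x-z|\,d\varrho(x)=-\log|\zeta|-\frac{d-2}2\log|1-\zeta^2|$. This is a Lipschitz function of $z$, since $m$ is bounded. Its boundary values are
\begin{equation}\label{eq:potential}
-\int\log|x-\lambda|\,d\varrho(x)=\frac{d-2}4\log\frac{d^2-\lambda^2}{q^2}-\frac12\log q\qquad(|\lambda|\le\lambda_*).
\end{equation}

We need the rigidity, delocalization and local law of Huang and Yau \cite[Theorems 1.2, 1.4 and 4.2]{HY}. For the form of the local law used here, see \cite[Theorem 3.6]{HYnotes}.

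\begin{theorem}\label{thm:HY}
There are $\fb\in(0,1/2)$ and an event $\Omega$ of probability $1-O(n^{-1/2})$ on which:
\begin{enumerate}
\item[(i)] For $2\le i\le n$, the $i$th largest eigenvalue $\lambda_i$ is within $n^{-\fb}$ of the upper $i/n$-quantile of $\varrho$. In particular $|\lambda_i|\le\lambda_*+n^{-\fb}$.
\item[(ii)] Every normalized eigenvector satisfies $\|f\|_\infty\le M:=\log^Cn$.
\item[(iii)] For all but $\sqrt n$ vertices $v$, the entries of $\cR=(A-z)^{-1}$ on the star at $v$ are within $n^{-\fb}$ of the entries of $\cR^\T$ on $S$, whenever $|z|\le2d$ and $\im z\ge n^{-1/2}$.
\end{enumerate}
\end{theorem}

From now on $|\lambda|\le\lambda_*+n^{-\fb}$. Then $|\lambda|$ is bounded away from $d$, so solutions of the recursion in \eqref{eq:rec} decay exponentially, uniformly in $\lambda$.

\subsection{Gaussian wave}
Regard $o$ and $1$ as each other's parent, so that every vertex $v$ of $\T$ has a parent $v^-$ and $q$ children. Let $g_v,\xi_v$ be standard Gaussians, independent of each other and of $(\Psi_o,\Psi_1)$. For $0\le\beta\le1$, set $(\Psi^\beta_o,\Psi^\beta_1)=(\Psi_o,\Psi_1)$, and for each child $w$ of $v$ set
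\begin{equation}\label{eq:build}
\Psi^\beta_w=\frac{\lambda\Psi^\beta_v-\Psi^\beta_{v^-}+\sqrt\beta\,\xi_v}{q}+\sqrt{1-\phi_\lambda(2)}\,(g_w-\bar g_v),
\end{equation}
where $\bar g_v$ is the mean of $g$ over the children of $v$. Then $\Psi^0$ is the Gaussian wave. Indeed, the eigenvalue equation fixes the sum over the children of $v$, and their differences are uncorrelated with all values not below $v$. We take $\Psi=\Psi^0$. The exponential decay noted above gives
\begin{equation}\label{eq:close}
|\Psi^\beta_w-\Psi_w|\le C\sqrt\beta\max_v|\xi_v|,
\end{equation}
where $v\neq w$ ranges over the path from $w$ to $\{o,1\}$. On the star,
\[
\Psi^\beta_S=\Psi_S+\sqrt\beta\,\xi_o\mathbf e,\qquad \mathbf e:=(0,0,1/q,\dots,1/q).
\]

Let $W$ be the $d$-dimensional space of vectors $x\in\R^S$ with $x_1+\dots+x_d=\lambda x_o$. For a process $U$ with $U_S\in W$, define
\[
F(U):=h(U_o,U_1,\dots,U_{d-1})-\tfrac d2h(U_o,U_1).
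\]
This is unchanged when $U$ is scaled. Put $\rho=\lambda/d$ and $\sigma=\sqrt{1-\rho^2}$. Given $\Psi_o$, the values $\Psi_1,\dots,\Psi_d$ have variance $\sigma^2$ and correlations $-1/q$. The two covariance determinants in $F(\Psi)$ are therefore $\sigma^{2q}(d/q)^{q-1}/q$ and $\sigma^2$, and
\begin{equation}\label{eq:FPsi}
F(\Psi)=\frac{d-2}4\log\frac{d^2-\lambda^2}{q^2}-\frac12\log q .
\end{equation}
This is the right side of \eqref{eq:potential}.

\section{Many colorings near an eigenvector}\label{sec:noise}
In this section and the next, fix $G\in\Omega$ and a nontrivial eigenvector $f$ with eigenvalue $\lambda$. The process $X=f\circ\pi$ is centered, is invariant under automorphisms of $\T$, and satisfies the eigenvalue equation. It therefore has the same covariance as $\Psi$. With $\Psi$ independent of $\pi$, define the smoothed process and its \emph{deficit} by
\[
U^t:=X+\sqrt t\,\Psi,\qquad \cD(t):=F(\Psi)-F(U^t).
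\]
We show that a large deficit would make the sum in Lemma~\ref{lem:first} large. Our parameters are
\[
\eta=n^{-\fb/(100d)},\qquad\delta=\eta^3,\qquad\cA=\delta\mathbb Z\cap[-2M,2M],\qquad\mu=\im m(\lambda+i\eta),\qquad\beta=\eta^2/\mu.
\]
Thus $|\cA|^{d+1}\le n^{1/10}$, and $c\eta^2\le\beta\le C\eta^{3/2}$ by \eqref{eq:imm}. Write $[x]=\delta\lfloor x/\delta\rfloor$, coordinatewise. Let $\widetilde U=U^\eta_S+\sqrt\beta\,\xi\mathbf e$, where $\xi$ is an independent standard Gaussian.

\begin{lemma}\label{lem:noise}
Let $\cY$ be the set of $y\in\cA^V$ with $\|y-f\|_\infty\le\eta^{1/3}$ and $\TV(\nu_{\tau(y)},[\widetilde U])\le C\eta^{1/4}$, for a suitable $C$. Then
\[
\sum_{y\in\cY}e^{-n\Sigma(\tau(y))}\ge\exp\big(n(\cD(\eta)-\eta^{1/5})\big).
\]
\end{lemma}
\begin{proof}
Put $z=\lambda+i\eta$ and $\beta_0=\eta/\mu\le C\sqrt\eta$. Let $Z\in\R^V$ be a centered Gaussian vector with covariance
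\[
\Gamma=\mu^{-1}\im\cR=\beta_0\big((A-\lambda)^2+\eta^2\big)^{-1}.
\]
Set $Y=f+\sqrt\eta Z$ and $y=[Y]$.

\paragraph{The coloring is usually in $\cY$.}
Parts (i) and (ii) of Theorem~\ref{thm:HY} give $\Gamma_{vv}\le M^2\tr\Gamma/n\le2M^2$. So $\|y-f\|_\infty\le\eta^{1/3}$, and hence $y\in\cA^V$, except with superpolynomially small probability.

Write the restriction of $Z$ to a star as $\bar Z+r\mathbf e$ with $\bar Z\in W$. Here $r$ is the value of $(A-\lambda)Z$ at the center. We have
\[
(A-\lambda)\im\cR=\eta\operatorname{Re}\cR,\qquad(A-\lambda)^2\im\cR=\eta-\eta^2\im\cR.
\]
With $\cR^\T$ in place of $\cR$, we would have $\Var Z_x=1$, $\Cov(r,Z_x)=O(\beta_0)$ for $x\in S$, and $\Var r=\beta_0-\eta^2$. By symmetry, the covariances at distances $k=1,2$ would then be $\phi_\lambda(k)+O(\beta_0)$. So at a vertex satisfying (iii), the covariance of $(\bar Z,r/\sqrt{\beta_0})$ is within $O(\sqrt{\beta_0}+n^{-\fb}/\eta)=O(\eta^{1/4})$ of that of $(\Psi_S,\xi)$. The latter is uniformly nondegenerate on $W\times\R$, so the two Gaussian laws are within $O(\eta^{1/4})$ in total variation. Scaling, adding $f$ and averaging over stars gives
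\[
\TV(\E\nu_{\tau(y)},[\widetilde U])=O(\eta^{1/4}).
\]

For concentration, let $s$ be the least eigenvalue of $\Gamma$, and write $Z=Z'+\sqrt s\,g$ with $g$ a standard Gaussian vector independent of $Z'$. Fix $\mathbf a\in\cA^{d+1}$. Each $g_v$ affects $\nu_{\tau(y)}(\mathbf a)$ by $O(1/n)$, so the variance given $Z'$ is $O(1/n)$. The mean given $Z'$ has partial derivatives $O(1/(n\sqrt s))$. By the Gaussian Poincar\'e inequality, its variance is $O(\|\Gamma\|/(ns))=O(1/(n\eta^2))$. The sum of the standard deviations over all $\mathbf a$ is thus $o(\eta^{1/4})$, and $\Pr[y\in\cY]=1-o(1)$.

\paragraph{The size of $\cY$.}
With probability $1-o(1)$, the density of $Y$ evaluated at $Y$ is at most $\exp(-h(Y)+n^{2/3})$. Each coloring corresponds to a cube of volume $\delta^n$, so $|\cY|\ge\frac12\delta^{-n}\exp(h(Y)-n^{2/3})$. By (i), \eqref{eq:potential} and \eqref{eq:FPsi},
\[
\frac{h(Y)}n=\frac12\log(2\pi e\beta)-\frac1n\sum_i\log|\lambda_i-z|=\frac12\log(2\pi e\beta)+F(\Psi)+O(\eta).
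\]
Therefore
\begin{equation}\label{eq:size}
\tfrac1n\log|\cY|\ge F(\Psi)+\tfrac12\log(2\pi e\beta)-\log\delta-O(\eta).
\end{equation}

\paragraph{The value of $\Sigma$.}
The law of $\widetilde U$ is a mixture of Gaussians with means $O(M)$ and a common covariance at least $c\eta^2I$. Its log-density has gradient $O(\eta^{-2}(|x|+M))$, and so varies by $O(\eta(|x|+M))$ on the cube containing $x$. Hence
\[
\Ent([\widetilde U])=h(\widetilde U)-(d+1)\log\delta+O(\eta M).
\]
The corresponding formula holds for the first two coordinates, which are $(U^\eta_o,U^\eta_1)$. A linear change of variables of determinant one gives
$h(\widetilde U)=h(U^\eta_o,\dots,U^\eta_{d-1})+\frac12\log(2\pi e\beta)$.

Values of $[\widetilde U]$ outside $\cA^{d+1}$ contribute superpolynomially little mass and entropy. On a set of $k$ points, laws within total variation distance $x\le1/2$ have entropies within $O(x\log(k/x))$. So for every $y\in\cY$,
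\[
\Sigma(\tau(y))=F(U^\eta)+\tfrac12\log(2\pi e\beta)-\log\delta+O(\eta^{1/4}\log n).
\]
Comparing with \eqref{eq:size} proves the lemma.
\end{proof}

\section{Small deficit implies a Gaussian star}\label{sec:stable}
The goal of this section is the following stability estimate.

\begin{prop}\label{prop:stable}
We always have $\cD(\eta)\ge-\eta$. If $\cD(\eta)\le2\eta^{1/5}$, then $\TV(U^\eta_S,\Psi_S)\le n^{-c}$.
\end{prop}

\subsection{The derivative of the deficit}
Give $W$ the inner product in which $\Psi_S$ is a standard Gaussian. There are unit vectors $u_0,\dots,u_d\in W$ with $x_o=\langle u_0,x\rangle$ and $x_i=\langle\rho u_0+\sigma u_i,x\rangle$. The vectors $u_1,\dots,u_d$ form a regular simplex in $u_0^\perp$:
\[
\langle u_i,u_j\rangle=-\frac1q\quad(i\ne j),\qquad\sum_{i=1}^du_i=0,\qquad\sum_{i=1}^du_iu_i^\top=\frac dq(I-u_0u_0^\top).
\]
Let $P_i$ be the orthogonal projection onto $W_i=\operatorname{span}(u_0,u_i)$, and let $P=P_1$. The vector $Px$ encodes $(x_o,x_1)$. Exchanging these two values acts on $W_1$ by a reflection $\Fl$. We also need an operator $Q$ on $W_1$. In the basis $(u_0,u_1)$, they are
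\[
\Fl=\begin{pmatrix}\rho&\sigma\\ \sigma&-\rho\end{pmatrix},\qquad
Q:=\begin{pmatrix}1&\omega\\ \omega&q\end{pmatrix},\qquad\omega:=\frac{(d-2)\rho}{2\sigma}.
\]
Let $Q_i$ be the same matrix in the basis $(u_0,u_i)$, extended by zero to $W$. Direct computation gives
\begin{equation}\label{eq:Q}
\sum_{i=1}^dQ_i=dI,\qquad Q+\Fl Q\Fl=dI\ \text{ on }W_1,\qquad\det Q=\frac{4q-\lambda^2}{4\sigma^2}.
\end{equation}

Let $p_t$ and $\bar p_t$ be the densities of $U^t_S$ on $W$ and of $PU^t_S$ on $W_1$. The first is invariant under permutations of the leaves, and the second under $\Fl$. Define the following functions of $(t,x)$:
\[
\ell=\log p_t(x),\quad\bar\ell=\log\bar p_t(Px),\quad\Lambda=\ell-\bar\ell,\quad w=P\nabla\Lambda,\quad H=\nabla^2\ell,\quad\bar H=\nabla^2\bar\ell .
\]
They become random variables when evaluated at $x=U^t_S$. The Fisher information matrices are $J=\E\nabla\ell\nabla\ell^\top=-\E H$ and $\bar J=\E\nabla\bar\ell\nabla\bar\ell^\top$. Put $j(t)=\tr J/d$. The Cram\'er--Rao bound and the identity $\nabla\ell=-t^{-1/2}\E[\Psi_S\mid U^t_S]$ give
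\begin{equation}\label{eq:CR}
1/(1+t)\le j(t)\le1/t.
\end{equation}
Since $X$ takes finitely many values on $S$, the densities are finite Gaussian mixtures. This justifies the differentiations and integrations by parts below.

\begin{lemma}\label{lem:fisher}
We have $-2\cD'(t)=\E\langle w,Qw\rangle$ and $\E|w|^2\le d/t$.
\end{lemma}
\begin{proof}
Since $\nabla\bar\ell=\E[P\nabla\ell\mid PU^t_S]$, we have
\begin{equation}\label{eq:ww}
\E\,ww^\top=PJP-\bar J.
\end{equation}
This gives the second claim. By de Bruijn's identity, $-2\cD'=\tr J-\frac d2\tr\bar J$. The two symmetries and \eqref{eq:Q} give $\tr J=\tr(QJ)$ and $\frac d2\tr\bar J=\tr(Q\bar J)$. Now apply \eqref{eq:ww}.
\end{proof}

Each entropy in $F(U^t)$ lies between its values for $\sqrt t\,\Psi$ and $\sqrt{1+t}\,\Psi$, so $\cD(n)=O(1/n)$. By \eqref{eq:Q}, the least eigenvalue of $Q$ is at least $-Cn^{-\fb}$. Writing $|Q|=(Q^2)^{1/2}$, we obtain
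\begin{equation}\label{eq:budget}
0\le\int_\eta^n\E\langle w,|Q|w\rangle\,dt\le2\cD(\eta)+Cn^{-\fb}\log n.
\end{equation}
This proves the first claim of Proposition~\ref{prop:stable}.

\subsection{The Hessian is almost constant}
Expansion enters through the next lemma. For a function $k$ on $W$ that is symmetric in the leaves, let $k^{(v)}$ be its value on the restriction of $U^t$ to the star at $v$.

\begin{lemma}\label{lem:mix}
For every such square-integrable $k$ and every $t>0$, we have $\Var k^{(o)}\le C\,\E(k^{(1)}-k^{(2)})^2$.
\end{lemma}
\begin{proof}
Let $v$ be at distance $r$ from $o$, where $r$ is a large even constant. There is a function $g$ on $V$ with $\E[k^{(u)}\mid\pi]=g(\pi(u))$ for all $u$. The transition matrix from $\pi(o)$ to $\pi(v)$ is $\phi_A(r)$. On $\Omega$, its nontrivial eigenvalues have modulus at most $1/2$. Hence $\Cov(g(\pi(o)),g(\pi(v)))\le\frac12\Var g(\pi(o))$.

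The maximal correlation between two jointly Gaussian vectors is attained by linear functions \cite[Chapter 10]{Jan}. For the restrictions of $\Psi$ to the stars at $o$ and $v$, it is therefore at most $1/2$ when $r$ is large. Hence $\E\Cov(k^{(o)},k^{(v)}\mid\pi)\le\frac12\E\Var(k^{(o)}\mid\pi)$.

Adding the two bounds gives $\Var k^{(o)}\le\E(k^{(o)}-k^{(v)})^2$. Now go from $o$ to $v$ in steps of length two, using invariance and the triangle inequality.
\end{proof}

\begin{lemma}\label{lem:hess}
Let $\Xi(t)=\frac1d\E\|H+j(t)I\|_{\mathrm{HS}}^2$. If $\cD(\eta)\le2\eta^{1/5}$, then $\int_\eta^nt\,\Xi(t)\,dt\le n^{-c}$.
\end{lemma}
\begin{proof}
Cover $[\eta,n]$ by $O(\log n)$ subintervals $[s,2s]$. It suffices to treat one of them. Both $t\,\Xi(t)\,dt$ and $\E\langle w,|Q|w\rangle\,dt$ are invariant under the scaling $X\mapsto X/\sqrt s$, $t\mapsto t/s$. So we may assume $t\in[1,2]$; the variance of $X$ plays no role in this proof.

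Write $g\approx g'$ if $\int_1^2\E|g-g'|^2dt\le n^{-c}$ for some $c=c(d)>0$. Call a function \emph{tame} if it is a polynomial, of bounded degree and with bounded coefficients, in derivatives of $\ell$ and $\bar\ell$ of positive bounded order in $(t,x)$. Any derivative of $p_t$, divided by $p_t$, is the conditional expectation given $U^t_S$ of a polynomial in $\Psi_S$. The analogous statement holds for $\bar p_t$. So each moment of a tame function is bounded, uniformly in $t\in[1,2]$ and in the law of $X$.

We use two rules, each a bounded number of times. First, if $g\approx0$ and $g,g'$ have bounded moments, then $gg'\approx0$ by H\"older's inequality. Second,
\begin{equation}\label{eq:rule}
g\text{ tame and }g\approx0\quad\Longrightarrow\quad\partial g\approx0
\end{equation}
for any partial derivative $\partial$ in $t$ or $x$. To see this, put $\chi(t)=(t-1)(2-t)$ and integrate by parts:
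\[
\int_1^2\chi\,\E(\partial g)^2dt=-\int_1^2\E\Big[g\big(\chi\,\partial^2g+\partial\chi\,\partial g+\chi\,\partial g\,\partial\ell\big)\Big]dt\le n^{-c}.
\]
The weight can be removed because $\E(\partial g)^2\le C$, and $\chi\ge n^{-c/2}$ outside a set of measure $O(n^{-c/2})$.

\paragraph{Step 1: $w\approx0$.}
If the least eigenvalue of $Q$ is at least $\eta^{1/10}$, this follows from \eqref{eq:budget}. Otherwise $\lambda$ is near a spectral edge, and $\omega=\pm\sqrt q+O(\eta^{1/10})$. With the same sign, put
\[
e_i=\frac{\pm u_0+\sqrt q\,u_i}{\sqrt d}\quad(1\le i\le d),\qquad e'=\frac{e_2+\dots+e_d}{\sqrt q}.
\]
Then $(e_i)$ is an orthonormal basis of $W$, and $(e_1,e')$ is one of $W_1$. Up to errors $O(\eta^{1/10})$, we have $Q=d\,e_1e_1^\top$, and by \eqref{eq:Q} the reflection $\Fl$ exchanges $e_1$ and $e'$ up to a common sign. Thus \eqref{eq:budget} gives only $\partial_1\Lambda=\langle w,e_1\rangle\approx0$, where $\partial_1$ is the derivative along $e_1$. We must show that $w':=\langle w,e'\rangle\approx0$.

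Differentiating $\partial_1\Lambda\approx0$ along $e_i$, for $i\ge2$, gives
\[
\langle e_1,He_i\rangle\approx q^{-1/2}\langle e_1,\bar He'\rangle=:\bar k.
\]
By permutation symmetry, all off-diagonal entries of $H$ in the basis $(e_i)$ are $\approx k$, where $k$ is their average. The function $k$ is symmetric in the leaves, and $k\approx\bar k$. Reversing the edge $(o,1)$ replaces $\bar H$ by $\Fl\bar H\Fl$, which preserves $\bar k$ up to $\approx$. So $k^{(1)}\approx k^{(o)}\approx k^{(2)}$, and Lemma~\ref{lem:mix} gives $k\approx\kappa(t):=\E k$.

In the basis $(e_i)$, the matrix $J$ has equal diagonal entries and off-diagonal entries $-\kappa$. Also $\bar J$ commutes with $\Fl$. Evaluate the quadratic form \eqref{eq:ww} at $e'$ and at $e_1$, and subtract. The result is
\begin{equation}\label{eq:kappa}
\E w'^2\approx-(q-1)\kappa(t).
\end{equation}

A second relation comes from the time derivative. The heat equations for $p_t$ and $\bar p_t$ give $2\partial_t\Lambda=\Delta\Lambda+|\nabla\Lambda|^2+2\langle\nabla\bar\ell,\nabla\Lambda\rangle$. Applying $\partial_1$, we get
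\[
2\partial_t\partial_1\Lambda=\Delta\partial_1\Lambda+2\langle\nabla\ell,\nabla\partial_1\Lambda\rangle+2\langle\bar He_1,w\rangle.
\]
By our two rules, all terms but the last are $\approx0$. Hence
\[
0\approx\langle\bar He_1,w\rangle\approx\sqrt q\,\bar kw'\approx\sqrt q\,\kappa(t)w'.
\]
Together with \eqref{eq:kappa}, this gives $\int_1^2(\E w'^2)^3dt\le n^{-c}$. So $w'\approx0$.

\paragraph{Step 2: $H\approx-jI$.}
Differentiating $w\approx0$ gives $PH\approx\bar H$. Since $\bar H$ is symmetric, $HP\approx PH$. By permutation symmetry, $HP_i\approx P_iH$ for all $i$.

A symmetric matrix commuting with every $P_i$ preserves $W_1\cap W_2=\R u_0$, and hence each line $\R u_i$. The only linear relation among $u_1,\dots,u_d$ is that they sum to zero, so such a matrix is scalar on $u_0^\perp$. Up to isometry, this linear system depends only on $d$. Consequently
\[
H\approx a\,u_0u_0^\top+b\,(I-u_0u_0^\top),\qquad a:=\langle u_0,Hu_0\rangle,\quad b:=\frac1d\sum_{i=1}^d\langle u_i,Hu_i\rangle.
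\]
Both $a$ and $b$ are symmetric in the leaves.

In the basis $(u_0,u_1)$ we now have $\bar H\approx\operatorname{diag}(a^{(o)},b^{(o)})$. Seen from the other end of the edge, the same statement reads $\Fl\bar H\Fl\approx\operatorname{diag}(a^{(1)},b^{(1)})$. Therefore
\[
a^{(1)}\approx\rho^2a^{(o)}+\sigma^2b^{(o)},\qquad b^{(1)}\approx\sigma^2a^{(o)}+\rho^2b^{(o)}.
\]
The same formulas hold for vertex $2$, so Lemma~\ref{lem:mix} gives $a\approx\E a$ and $b\approx\E b$. Taking expectations in the first formula gives $\E a\approx\E b$, since $\sigma\ge c$. As $\E\tr H=-dj$, we conclude that $H\approx-jI$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
It remains to prove the second claim. Let $n^{-c_1}$ be the bound in Lemma~\ref{lem:hess}, and put $T=n^{c_1/3}$. We decrease $c_1$ if necessary, so that $1/T\ge\eta$. The Bakry--\'Emery identity $\frac{d}{dt}\tr J=-\E\|H\|_{\mathrm{HS}}^2$ (see \cite{Vil}) becomes
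\begin{equation}\label{eq:ric}
j'=-j^2-\Xi.
\end{equation}
We integrate it backwards from time $T$.

Let $\widehat X=\E[X_S\mid U^T_S]$. The mutual information of $X_S$ and $U^T_S$ is at most $\frac d2\log(1+1/T)$, and $|X_S|\le CM$. Pinsker's inequality therefore gives $\E|\widehat X|^2\le CM^2/T$. At time $T$ we have $\nabla\ell=(\widehat X-U^T_S)/T$, so
\[
j(T)=\frac{T-1+\E|\widehat X|^2/d}{T^2},\qquad\frac1{j(T)}=T+1+O(M^2/T).
\]
By \eqref{eq:CR} and \eqref{eq:ric}, we have $(1/j)'\le1+(1+t)^2\Xi\le1+4Tt\,\Xi$ on $[1/T,T]$. Hence $j(1/T)\le1+n^{-c}$.

The relative entropy of $U^t_S$ with respect to $\Psi_S$ is $D(t)=h(\Psi_S)-h(U^t_S)+\frac d2t$, where the entropies are taken on $W$. The Gaussian logarithmic Sobolev inequality gives
\[
D(1/T)\le\tfrac d2\big(j(1/T)-1+1/T\big)\le n^{-c}.
\]
Finally, $(tj)'=j(1-tj)-t\,\Xi\ge-t\,\Xi$, so $tj(t)\le3/T$ on $[\eta,1/T]$. By de Bruijn's identity,
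\[
D(\eta)\le D(1/T)+\frac d2\int_\eta^{1/T}j(t)\,dt\le n^{-c}.
\]
Pinsker's inequality completes the proof.
\end{proof}

\section{Counting nodal domains in random regular graphs}\label{sec:count}
We now pass from one star to the whole graph. Fix $\eps=n^{-c_0}\ge\eta^{1/5}$, where $c_0=c_0(d)>0$ is small. Call a template \emph{$\lambda$-Gaussian} if $\TV(\nu_\tau,[\Psi^\beta_S])\le\eps$, with $\beta=\beta(\lambda)$ as in Section~\ref{sec:noise}.

\begin{prop}\label{prop:transfer}
For each template $\tau$, let $\cB_\tau$ be an event with $\Pr_\tau[\cB_\tau]\le\exp(-n\eta^{1/6})$. With probability $1-O(n^{-1/2})$, every nontrivial eigenvector $f$, with eigenvalue $\lambda$, admits a coloring $y$ such that
\[
\|y-f\|_\infty\le\eta^{1/3},\qquad\tau(y)\text{ is $\lambda$-Gaussian},\qquad G\notin\cB_{\tau(y)}.
\]
\end{prop}
\begin{proof}
Assume $\Omega$ and the conclusion of Lemma~\ref{lem:first}, both for the sure events (with $p=1$) and for the events $\cB_\tau$. None of these assumptions refers to $f$.

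The bound with $p=1$ and Lemma~\ref{lem:noise} give $\cD(\eta)\le2\eta^{1/5}$. By Proposition~\ref{prop:stable}, $\tau(y)$ is then $\lambda$-Gaussian for every $y\in\cY$. Since $\cD(\eta)\ge-\eta$, the sum in Lemma~\ref{lem:noise} is at least $\exp(-2n\eta^{1/5})$. The colorings with $G\in\cB_{\tau(y)}$ contribute at most $\exp(\sqrt n-n\eta^{1/6})$, which is smaller.
\end{proof}

Next we describe $\Pr_\tau$ locally. An \emph{exploration} starts at a uniform vertex, identified with $o$, whose half-edges are put in random order. Each step chooses an unmatched half-edge at a visited vertex, using the colors seen so far. It reveals the partner, visits the partner's vertex, and orders the other half-edges there at random. The template shows the colors of all visited vertices and of their neighbors. We regard these as colors of vertices of $\T$.

\begin{lemma}\label{lem:explore}
Let $\tau$ be $\lambda$-Gaussian. There is a symmetric set of \emph{bad} types, accounting for $O(\sqrt\eps\,n)$ half-edges and including all $(a,b)$ with $\min(|a|,|b|)\le\sqrt\eps$, with the following property. Suppose an exploration visits at most $L\le\eps^{-1/4}$ vertices and follows no bad half-edge. Then it can be coupled with \eqref{eq:build} so that, with probability $1-O(L\sqrt\eps)$, no vertex is visited twice, and each color seen at a vertex $v\in\T$ equals $[\Psi^\beta_v]$ and is within $\sqrt\eta$ of $\Psi_v$.
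\end{lemma}
\begin{proof}
Let $K_\tau(a,b)$ be the law under $\nu_\tau$ of the last $q$ entries, given that the first two are $(a,b)$. Let $K(a,b)$ be the law of the rounded children of $v$ in \eqref{eq:build}, given $(\Psi^\beta_v,\Psi^\beta_{v^-})=(a,b)$. Before rounding, the children have conditional covariance at least $c\eta^2I$. So moving $(a,b)$ by $O(\delta)$ changes $K(a,b)$ by $O(\eta^2)$ in total variation. Since $\tau$ is $\lambda$-Gaussian, it follows that
\[
\sum_{a,b}\nu^e_\tau(a,b)\TV\big(K_\tau(a,b),K(a,b)\big)\le C\eps.
\]
Declare $(a,b)$ and $(b,a)$ bad if this distance exceeds $\sqrt\eps$, or $N_{ab}<\sqrt n$, or $\min(|a|,|b|)\le\sqrt\eps$. The bad types have $\nu^e_\tau$-mass $O(\sqrt\eps)$.

The first star can be coupled with error $\eps$. Now follow a half-edge of a type $(b,a)$ that is not bad. Up to an error $O(L/\sqrt n)$, its partner is uniform among all half-edges of type $(a,b)$ and lies at a new vertex. The new colors then have law $K_\tau(a,b)$, so the coupling extends with error $O(\sqrt\eps)$. The at most $L$ variables $\xi_v$ that we use are all bounded by $\log n$, except with superpolynomially small probability. The last assertion now follows from \eqref{eq:close}.
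\end{proof}

Only $O_B(\sqrt\eps\,n)$ vertices are within a fixed distance of a bad edge. So for a fixed ball $B\subset\T$, the lemma gives
\begin{equation}\label{eq:ball}
\TV\big((y\circ\pi)|_B,[\Psi^\beta]|_B\big)=O_B(\sqrt\eps),
\end{equation}
where $y$ is the coloring given by $\tau$, and we average over both $\pi$ and $\Pr_\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N(y)$ be the number of strong nodal domains of $y$. A switching changes it by at most two. By \eqref{eq:azuma}, we may apply Proposition~\ref{prop:transfer} with
\[
\cB_\tau=\big\{|N(y)-\E_\tau N(y)|\ge n\eta^{1/20}\big\}.
\]
For the resulting coloring $y$, the vectors $f$ and $y$ have the same nonzero sign at each endpoint of every edge that is not bad. So the weak or strong domains of $f$ that touch no bad edge are exactly the strong domains of $y$ that touch no bad edge. There are $O(\sqrt\eps\,n)$ other domains. It remains to estimate $\E_\tau N(y)$ for a $\lambda$-Gaussian template.

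Form the graph on $V$ whose edges are those that are not bad and join vertices of the same sign. Let $D_v$ be the component of $v$ in this graph. Then
\[
N(y)=\sum_v\frac1{|D_v|}+O(\sqrt\eps\,n).
\]
Put $L=\lfloor\eps^{-1/4}\rfloor$. Call $v$ \emph{spoiled} if $|D_v|<L$ and $D_v$ touches a bad edge. There are $O(L\sqrt\eps\,n)$ spoiled vertices.

Explore $D_v$ from a uniform vertex $v$, until it is exhausted or $L$ vertices have been visited. Suppose the coupling of Lemma~\ref{lem:explore} succeeds. Then the visited vertices lie in $\cC$. If $|D_v|<L$ and $v$ is not spoiled, then $\Psi$ has the opposite sign at all their other neighbors, so they form all of $\cC$. Thus $\min(|D_v|,L)=\min(|\cC|,L)$ with probability $1-O(L\sqrt\eps)$, and
\[
\tfrac1n\E_\tau N(y)=\cN_d(\lambda)+O(1/L+L\sqrt\eps)=\cN_d(\lambda)+O(\eps^{1/4}).
\]
This proves the asymptotic formula. The linear lower bound follows from Proposition~\ref{prop:density}.
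\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
For $x\in\cA^B$, let $\Phi_x=\Pr_\pi[y(\pi(v))\le x_v\ \forall v\in B]$. A switching changes $\Phi_x$ by $O_B(1/n)$, and there are polynomially many $x$. So we may apply Proposition~\ref{prop:transfer} to the event that $|\Phi_x-\E_\tau\Phi_x|\ge\eta^{1/20}$ for some $x$. By \eqref{eq:ball}, this proves the theorem with $y$ in place of $f$ and $[\Psi^\beta]$ in place of $\Psi$. To finish, use $\|y-f\|_\infty\le\eta^{1/3}$, the bound \eqref{eq:close}, and the fact that each $\Psi_v$ has a bounded density.
\end{proof}

\section{Giant nodal domains}\label{sec:giant}
We prove Theorem~\ref{thm:giant} by sprinkling, in the manner of \cite{AKS,BR}. We first show that infinite domains of the wave survive a slight thinning. Constants in this section may depend on the fixed parameters.

For a large constant $K$, call an edge of $\T$ with values $(a,b)$ \emph{moderate} if $1/K<\max(|a|,|b|)<K$. We will use the following consequence of \eqref{eq:build}.
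\begin{itemize}
\item[$(*)$] Given the values on an edge, the next two values along a fixed outgoing path have an everywhere positive joint density. For moderate edges it is bounded below on each compact set, uniformly in the edge values, $\lambda$ and $\beta$.
\end{itemize}

\begin{lemma}\label{lem:rays}
If $K$ is large, then almost surely every ray has infinitely many edges that are moderate for $\Psi$.
\end{lemma}
\begin{proof}
Along a path of length $r$, the covariance matrix of $\Psi$ has norm at most $C$, and each value has variance at least $c$ given the preceding ones. If no edge is moderate, then either $r/2$ of the values lie in $[-1/K,1/K]$, or the sum of their squares is at least $K^2r/4$. This has probability at most $2^{r+1}(C/K)^{r/2}+C^re^{-cK^2r}$. Take a union bound over the at most $d^r$ paths from a given vertex, and let $r\to\infty$.
\end{proof}

\begin{lemma}\label{lem:thin}
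Let $|\lambda|\le\lambda_*$, and keep each edge of $\T$ independently with probability $p$. As $p\to1$, the probability that a ray of kept edges from $o$ lies in $\{\Psi>0\}$ tends to $\theta_d(\lambda)$.
\end{lemma}
\begin{proof}
Assume $\theta_d(\lambda)>0$, and condition on $\Psi_o>0$. We claim that $\cC$ almost surely has at least three ends when it is infinite.

Explore $\cC$, stopping along each path at its $m$th moderate edge, and let $\mathcal F_m$ be the information revealed. This exploration is finite by Lemma~\ref{lem:rays} and K\H{o}nig's lemma. Given $\mathcal F_m$, the branches of $\cC$ beyond the stopping edges are independent. There is at least one such branch if $\cC$ is infinite.

Suppose $\lambda>0$. By $(*)$ and $\theta_d(\lambda)>0$, the branch beyond any positive edge is infinite with positive probability. If $0<\Psi_{v^-}<\lambda\Psi_v$, then all children of $v$ are positive with positive probability. Using $(*)$ to reach such vertices twice, we see that the branch beyond a moderate positive edge has at least three ends with probability at least $c$. L\'evy's zero-one law gives the claim.

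Suppose $\lambda\le0$. Given nonnegative values on an edge, not both zero, the conditional mean of $\Psi$ is negative at all children or at all grandchildren. By compactness, the branches beyond the stopping edges are therefore infinite with probabilities $s_i\le1-c$. On $\{|\cC|=\infty\}$, L\'evy's law gives $\prod_i(1-s_i)\to0$ as $m\to\infty$, so $\sum_is_i\to\infty$. The conditional probability of at least three infinite branches then tends to one, and the claim follows again.

In an invariant bond percolation on $\T$, clusters with at least three ends almost surely have branching number greater than one \cite{Hag}. Such trees have critical probability less than one \cite{Lyo}. So, in the monotone coupling of the thinnings, an infinite $\cC$ contains an infinite kept cluster for some $p<1$. The finite path from $o$ to that cluster is kept for $p$ close enough to one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:giant}]
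Since $-f$ is also an eigenvector, it suffices to treat positive domains. Fix $\lambda_0\in[-\lambda_*,\lambda_*]$ and put $\theta=\theta_d(\lambda_0)$. We find a neighborhood of $\lambda_0$ such that, with probability $1-O(n^{-1/2})$, every eigenvector with eigenvalue in it satisfies:
\begin{enumerate}
\item[(a)] for some constant $L$, at most $(\theta+\gamma)n$ vertices lie in positive domains of size at least $L$;
\item[(b)] some strong positive domain has at least $(\theta-5\gamma)n$ vertices.
\end{enumerate}
This suffices. Indeed, every neighborhood of a point of $[-\lambda_*,\lambda_*]$ contains eigenvalues, by Theorem~\ref{thm:HY}. Comparing (a) and (b) at two points shows that $\theta_d$ varies by $O(\gamma)$ within each of our neighborhoods. Now take a finite cover and rescale $\gamma$.

Part (a) follows from Theorem~\ref{thm:wave}, because $\Pr[\Psi_o>0,|\cC|\ge L]$ is continuous in $\lambda$ and decreases to $\theta$ at $\lambda_0$.

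For (b), let $\tau$ be $\lambda$-Gaussian with $\lambda$ near $\lambda_0$, and put $V^+=\{y>\eta^{1/3}\}$. By Proposition~\ref{prop:transfer}, it is enough to show that $V^+$ has a component of size at least $(\theta-5\gamma)n$ with $\Pr_\tau$-probability $1-e^{-cn}$. Choose $p<1$ so that the probability in Lemma~\ref{lem:thin} at $\lambda_0$ is at least $\theta-\gamma$. Keep each edge with probability $p$, and cut each other edge into two \emph{free} half-edges. A \emph{cluster} is a component of the kept edges within $V^+$.

\paragraph{Large clusters have free half-edges of most types.}
Let $\mathcal P$ be the set of types in $(1,2)^2$, so that $\nu^e_\tau(\mathcal P)\ge c$. Call $\mathcal Q\subseteq\mathcal P$ \emph{heavy} if $\nu^e_\tau(\mathcal Q)\ge\nu^e_\tau(\mathcal P)/3$. The squares that round into a heavy set have total area at least $c$. Measure distances within clusters. Call a vertex \emph{$\mathcal Q$-poor} if its cluster reaches distance $R$ from it, but has no free half-edge with type in $\mathcal Q$ within distance $R+1$ of it.

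By \eqref{eq:ball}, we may estimate the probability of being poor using $[\Psi^\beta]$. At each moderate edge of the cluster of $o$, perform a trial on a fixed outgoing path of two further edges. The trial succeeds if the first edge is kept and the second is cut and has type in $\mathcal Q$. By $(*)$, it succeeds with conditional probability at least some $c_*>0$, uniformly over heavy $\mathcal Q$.

Trials at one level are conditionally independent, and are decided two levels later. Treat even and odd levels separately. The probability that there are at least $2m$ trials up to level $R$ and all of them fail is then at most $2(1-c_*)^m$. Choose $m$ to make this at most $\gamma/10$.

By Lemma~\ref{lem:rays} and K\H{o}nig's lemma, we can choose $R$ so that, with probability greater than $1-\gamma/10$, every path of length $R$ from $o$ has at least $2m$ moderate edges for the wave at $\lambda_0$. This is an open condition, so the bound persists for $\Psi^\beta$ when $\lambda$ is near $\lambda_0$ and $n$ is large. Hence the expected number of $\mathcal Q$-poor vertices is at most $\gamma n/4$. There are $e^{o(n)}$ sets $\mathcal Q$. By \eqref{eq:azuma}, with probability $1-e^{-cn}$, each heavy $\mathcal Q$ has at most $\gamma n/2$ poor vertices.

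Put $\kappa=\gamma/(2d^{R+3})$, and fix a constant $L\ge d^{R+1}$ that is large in terms of $\kappa$. Call a cluster \emph{big} if it has at least $L$ vertices. After shrinking the neighborhood of $\lambda_0$, \eqref{eq:ball} and \eqref{eq:azuma} show that big clusters cover at least $(\theta-2\gamma)n$ vertices with probability $1-e^{-cn}$. Condition on kept edges for which this bound and the bound on poor vertices hold.

Let $D$ be a union of big clusters with $|D|\ge\gamma n$. For each heavy $\mathcal Q$, at least $\gamma n/2$ vertices of $D$ are not poor. So $D$ has at least $\gamma n/(2d^{R+2})=\kappa dn$ free half-edges with type in $\mathcal Q$. Consequently, the types $(a,b)\in\mathcal P$ for which $D$ has fewer than $\kappa N_{ab}$ free half-edges do not form a heavy set.

\paragraph{Rematching joins the large clusters.}
Given the kept edges, the free half-edges form a uniform compatible matching. Let $D,D'$ be disjoint unions of big clusters, each of size at least $\gamma n$. For a set of types $(a,b)$ of mass at least $\nu^e_\tau(\mathcal P)/3$, the set $D$ has at least $\kappa N_{ab}$ free half-edges of type $(a,b)$, and $D'$ has at least $\kappa N_{ab}$ of type $(b,a)$. The expected number of edges between $D$ and $D'$ is thus at least $c\kappa^2n$. By \eqref{eq:azuma}, there is no such edge with probability at most $2e^{-c\kappa^4n}$, where $c$ does not depend on $L$.

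There are at most $3^{n/L}$ pairs $(D,D')$. Since $L$ is large, all of them are joined with probability $1-e^{-cn}$. On this event, one component of $V^+$ contains all but at most $3\gamma n$ of the vertices in big clusters. Otherwise the components could be grouped into two parts, each with at least $\gamma n$ such vertices. This proves (b).
\end{proof}

\end{document}
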